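\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\cO{{\mathcal O}}
\DeclareMathOperator{\ord}{ord}

\title{Handles and nodes in algebraic cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the handles of an algebraic cobordism between torus knots cannot be exchanged for double points. This follows from an inequality for the Puiseux exponents of a plane curve in terms of its degree and geometric genus. For rational curves of degree $d$, it bounds the exponents by a multiple of $d^{3/2}$. As an application, we obtain a sub-quadratic bound for the order of a weak focus of a polynomial Li\'enard equation.
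\end{abstract}

\maketitle

\section{Introduction}

By the Thom conjecture~\cite{KM}, smooth algebraic curves in $\C^2$ are a source of minimal cobordisms between links. Baader~\cite{Ba} showed that the cobordism distance of the torus links $T(a,b)$ and $T(c,d)$ exceeds the difference of their Euler characteristics by at most $2(a+b+c+d)$. Up to a linear error, only the areas $ab$ and $cd$ matter. He asked whether the Gordian distance of torus knots behaves in the same way, and pointed out that not even a sub-quadratic error term is known. A sequence of crossing changes sweeps out an immersed annulus, so a positive answer would mean that the handles of these cobordisms can be exchanged for double points. We will see that for algebraic curves this fails, by a wide margin.

Let $a<b$ and $c,d$ be two pairs of coprime integers, all at least $2$. We say that $T(a,b)$ is \emph{$g$-adjacent} to $T(c,d)$ if some curve of the form
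$$y^c-x^d+\sum_{ci+dj<cd} \lambda_{ij}x^iy^j=0$$
has geometric genus $g$ and a singular point with link $T(a,b)$. Such a curve is irreducible, and its link at infinity is $T(c,d)$. It defines a singular cobordism of genus $g$ between the two knots. We put no restriction on the number or the type of its other singular points. The case $g=0$ is the algebraic counterpart of a sequence of crossing changes (compare \cite{Fe1}, \cite{BL}).

\begin{theorem}
There is a constant $\gamma$ such that, whenever $T(a,b)$ is $g$-adjacent to $T(c,d)$,
$$ab^2 \leq \gamma \, cd \, (c+d+g).$$
\end{theorem}

Up to the constant, this is sharp for the curves that realise Baader's cobordisms between $T(p,kq)$ and $T(kp,q)$, when $q \geq 2p$. These curves have $ab=cd$. In contrast, for $g=0$ and $c \leq d$, the theorem gives
$$ab \leq \sqrt{2\gamma} \, \sqrt{a/c} \; cd.$$
Thus algebraic crossing changes that lower the braid index by a large factor use up almost all of the area.

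Theorem~1 is a special case of a statement on arbitrary plane curves. A branch of multiplicity $a$ has a parametrisation $x=t^a$, $y=\sum_{j \geq a} y_jt^j$ in suitable local coordinates. Its \emph{characteristic exponents} are the indices at which the greatest common divisor of $a$ and the exponents seen so far drops. We call the value of this divisor just before the drop the \emph{period} of the exponent. A branch with link $T(a,b)$ has the single characteristic exponent $b$, of period $a$.

\begin{theorem}
There is a constant $\gamma$ with the following property. Let $C \subset \C^2$ be an irreducible curve of geometric genus $g$, whose equation has degree $d$ in $x$ and degree $c$ in $y$. Let $b_1,\ldots,b_r$ be characteristic exponents of $r$ distinct branches of $C$, all of period at least $e \geq 2$. Then
$$e\,(b_1+\ldots+b_r)^2 \leq \gamma \, cd \, (c+d+g).$$
\end{theorem}

In particular, a rational plane curve of degree $d$ can have a singularity $y^2=x^b$ only if $b \leq 2\sqrt{\gamma} \, d^{3/2}$. The genus formula gives a quadratic bound, whereas a count of parameters predicts a linear one. Orevkov~\cite{Or} derived a linear bound from the Bogomolov--Miyaoka--Yau inequality for rational curves having only cusps. Borodzik and \.Zo\l\k{a}dek~\cite{BZ1} extended this to polynomial curves with double points, but their bound contains the number of double points, which is typically quadratic. Signatures and semigroups (\cite{Fe1}, \cite{BL}) also give quadratic bounds. To our knowledge, no bound of smaller order was known.

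The same exponent governs a classical local version of Hilbert's sixteenth problem~\cite{CL}.

\begin{theorem}
There is a constant $\gamma'$ with the following property. Let $\varphi$ and $\psi$ be real polynomials of degrees $k,l \geq 1$, with $\psi(0)=0$ and $\psi'(0)>0$. If the origin is a weak focus of order $\nu$ of the Li\'enard equation $\ddot{x}+\varphi(x)\dot{x}+\psi(x)=0$, then
$$\nu \leq \gamma' \sqrt{kl(k+l)}.$$
\end{theorem}

The best previous general bound that we know of is about $kl/4$, again due to Borodzik and \.Zo\l\k{a}dek~\cite{BZ2}.

We should say what remains open. We do not settle Baader's question for the Gordian distance itself, only its algebraic version as defined above. Neither do we reach the linear bound expected for rational curves. Our constants can be read off from the proofs, but they are large.

The proof of Theorem~2 starts by interpolating the curve together with its slope. This produces a differential equation of low degree, which turns the curve into a leaf of a foliated surface. A leaf cannot have large cusps, because of the Bogomolov--Sommese vanishing theorem. The passage from a differential equation to a foliated surface goes back to Bogomolov~\cite{Bo}. Lifting curves by their slopes and then interpolating was used by Ellenberg, Solymosi and Zahl~\cite{ESZ} to count tangencies, also with an exponent $3/2$. Our bookkeeping of blow-ups follows~\cite{Or}.

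Sections~2 and~3 contain the two halves of the proof of Theorem~2. In Section~4 we return to scissor cobordisms and crossing changes. The application to Li\'enard equations is the subject of Section~5. We write $A \lesssim B$ if $A$ is at most an absolute constant times $B$.

\section{A differential equation for the curve}

Let $f(x,y)=0$ be the equation of $C$, and let $\Gamma$ be the compact Riemann surface of genus $g$ that normalises it. Then $x$ and $y$ are meromorphic functions on $\Gamma$, of degrees $c$ and $d$. The given branches correspond to distinct points $p_1,\ldots,p_r \in \Gamma$. Let $a_i$ be the multiplicity of the $i$-th branch, and let $e_i \geq e$ be the period of $b_i$. Set
$$B=b_1+\ldots+b_r, \qquad n=2(c+d+g), \qquad z=\frac{dy}{dx}.$$
Our goal is the estimate $eB^2 \lesssim cdn$.

The multiplicity $a_i$ is the order of $x-x(p_i)$ or the order of $y-y(p_i)$ at $p_i$. The statement is symmetric in $x$ and $y$, so we may treat the two kinds of branches separately, at the cost of a factor $4$. We therefore assume that $x=x(p_i)+t^{a_i}$ for a local coordinate $t$ at $p_i$, for every $i$. Then $z$ is holomorphic at $p_i$, and
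\begin{equation}
x \in \C[[t^{e_i}]], \qquad y \in \C[[t^{e_i}]]+(t^{b_i}), \qquad z \in \C[[t^{e_i}]]+(t^{b_i-a_i}).
\label{period}
\end{equation}

The differential $dx$ has at most $2c$ poles, hence at most $2g-2+2c$ zeros, and similarly for $dy$. This gives $\deg z \leq n$ and $\sum (a_i-1) \leq n$. Moreover $a_i \geq e \geq 2$, and $g \leq (c-1)(d-1)$ by the genus formula on $\PP^1 \times \PP^1$. Therefore
\begin{equation}
\deg z \leq n, \qquad er \leq \sum_{i=1}^r a_i \leq 2n, \qquad n \leq 4cd.
\label{basic}
\end{equation}

We will use the following observation twice.

\begin{lemma}
Let $u_0,\ldots,u_k \in \C[[t]]$ be distinct roots of a polynomial $F$ with coefficients in $\C[[t]]$. Then
$$\ord F'(u_0) \geq \sum_{j=1}^k \ord (u_0-u_j).$$
\end{lemma}

\begin{proof}
We can write $F(Z)=G(Z)\prod_{j}(Z-u_j)$, where $G$ has coefficients in $\C[[t]]$. Now differentiate at $u_0$.
\end{proof}

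For the $e_i$-th roots of unity $\zeta$, the series $y(\zeta t)$ are distinct roots of $f(x(t),\cdot)$. By~(\ref{period}), they agree modulo $t^{b_i}$. Lemma~1 gives
\begin{equation}
\ord_{p_i} f_y \geq (e_i-1)\,b_i.
\label{polar}
\end{equation}
The function $f_y$ does not vanish identically on $\Gamma$, and it has at most $2cd$ poles. Summing over $i$, we obtain the quadratic bound
\begin{equation}
eB \leq 4cd.
\label{quadratic}
\end{equation}

Let $h_1=\lfloor n/c \rfloor$ and $h_2=\lfloor n/d \rfloor$. Let $\mu$ be the smallest positive integer with
$$e\mu^2h_1h_2 \geq 6n.$$
If $\mu \geq 2$, then $e\mu^2h_1h_2 \leq 4e(\mu-1)^2h_1h_2<24n$. If $\mu=1$, then $h_1h_2 \leq n^2/(cd) \leq 4n$, by~(\ref{basic}). In both cases,
\begin{equation}
\mu^2h_1h_2 \leq 12n.
\label{mu}
\end{equation}
We call a polynomial in three variables $x,y,z$ \emph{admissible} if its degrees in these variables are at most $\mu h_1$, $\mu h_2$ and $\mu$, respectively. An admissible polynomial defines a meromorphic function on $\Gamma$ with at most
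$$\mu (h_1c+h_2d+\deg z) \leq 3\mu n$$
poles. So this function either vanishes identically, or has at most $3\mu n$ zeros, counted with multiplicity.

\begin{proposition}
If $B>5\mu n$, there is an irreducible admissible polynomial $P$ such that $P$ vanishes identically on $\Gamma$ and its partial derivative $P_z$ does not.
\end{proposition}

\begin{proof}
By~(\ref{basic}), we have $\sum (b_i-a_i)>3\mu n$. Choose integers $s_i$ with $0 \leq s_i \leq b_i-a_i$ and $\sum s_i=3\mu n+1$. By~(\ref{period}), every polynomial in $x,y,z$ is a series in $t^{e_i}$ modulo $t^{s_i}$. Hence vanishing to order $s_i$ at $p_i$ imposes at most $s_i/e+1$ linear conditions. The total number of conditions is at most
$$\frac{3\mu n+1}{e}+r \leq \frac{6\mu n}{e} \leq \mu^3h_1h_2.$$
This is smaller than the dimension of the space of admissible polynomials. A non-zero solution has more than $3\mu n$ zeros on $\Gamma$, so it vanishes identically on $\Gamma$.

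Among the non-zero admissible polynomials vanishing on $\Gamma$, let $P$ have minimal total degree. Then $P$ is irreducible. Suppose that $P_z$ vanishes on $\Gamma$. By minimality, $P_z$ is the zero polynomial, so $P$ is a constant multiple of $f$. But then $f_y$ is admissible, and~(\ref{polar}) implies $B \leq 3\mu n$, a contradiction.
\end{proof}

\section{Cusps of algebraic leaves}

In this section, up to the proof of Theorem~2, we assume $B>5\mu n$ and fix a polynomial $P$ as in Proposition~1.

Let $S$ be the closure of $\{P=0\}$ in $Y=\PP^1 \times \PP^1 \times \PP^1$, and let $C' \subset S$ be the image of $\Gamma$ under $(x,y,z)$. Since $P_z$ does not vanish on $C'$, the surface $S$ is smooth at the generic point of $C'$, and the projection
$$\pi=(x,y): S \to \PP^1 \times \PP^1$$
is unramified there. Let $\sigma: X_0 \to S$ be the minimal resolution of the normalisation of $S$. We write $K_0$ for the canonical class of $X_0$, and $C_0 \subset X_0$ for the strict transform of $C'$. Let $H$ denote the very ample class of degree $(h_1,h_2,1)$ on $Y$, as well as its pull-backs to $X_0$ and to blow-ups of $X_0$. These pull-backs are nef, with positive square.

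\begin{lemma} The surface $X_0$ has the following properties.
\begin{enumerate}
\item[(i)] The class $K_0+3H$ is nef.
\item[(ii)] We have $H \cdot C_0 \leq 3n$, $K_0 \cdot C_0 \leq 3\mu n$, $H^2 \leq 72n$ and $K_0 \cdot H \leq 72n$.
\item[(iii)] There is a non-zero section $V$ of $T_{X_0} \otimes \cO(2\mu H)$ which is tangent to $C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the cone theorem \cite[Theorem~1.24]{KoM}, the closed cone of curves is generated by classes on which $K_0$ is non-negative, together with irreducible curves $Z$ satisfying $-3 \leq K_0 \cdot Z<0$. It suffices to show that $H \cdot Z \geq 1$ for these curves. Otherwise $Z$ would be contracted by $\sigma$, so $Z^2<0$. Then $Z$ would be a $(-1)$-curve, contradicting the minimality of the resolution.

(ii) The first inequality is $h_1c+h_2d+\deg z \leq 3n$. Next, write
$$K_0=\sigma^*(K_Y+S)-\Delta,$$
where $\Delta$ is supported over the singular locus of $S$. The image of $\Delta$ on the normalisation of $S$ is the conductor, which is effective. Furthermore, $K_0$ is non-negative on all curves contracted by $\sigma$. Hence $\Delta$ is effective, by the negativity lemma \cite[Lemma~3.39]{KoM}. It does not contain $C_0$. Since $P$ is admissible, both $\mu H-S$ and $\mu H-(K_Y+S)$ are nef on $Y$. It follows that
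$$K_0 \cdot C_0 \leq \mu H \cdot C_0, \qquad K_0 \cdot H \leq \mu H^2, \qquad H^2 \leq 6\mu h_1h_2,$$
where $6h_1h_2$ is the cube of $H$ on $Y$. Now apply~(\ref{mu}).

(iii) Consider the vector field
$$V=P_z\,(\partial_x+z\,\partial_y)-(P_x+zP_y)\,\partial_z.$$
Its coefficients have degrees at most $(\mu h_1,\mu h_2,\mu+1)$, so it extends to a section of $T_Y \otimes \cO(2\mu H)$. It annihilates $P$, and is therefore tangent to $S$. Differentiating the identity $P=0$ along $\Gamma$ shows that $V$ restricts to $P_z \frac{d}{dx}$ on $C'$. Hence $V$ is tangent to $C'$ and does not vanish identically on $S$. Locally on $Y$, we may trivialise $\cO(H)$ and regard $V$ as a vector field. Vector fields lift to the normalisation~\cite{Se}, and from there to the minimal resolution \cite[Proposition~1.2]{BW}. The local lifts are unique, so they define the required section.
\end{proof}

We now resolve the singularities of $C_0$. Let $X \to X_0$ be a sequence of blow-ups, each centred at a singular point of the reduced total transform of $C_0$, such that the final reduced total transform $D \subset X$ has simple normal crossings. Let $m_j \geq 2$ be the multiplicity of the reduced total transform at the $j$-th centre. The following estimate is the main point of the proof. Note that nodes contribute nothing to the sum.

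\begin{proposition} For every such sequence of blow-ups,
$$\sum_j (m_j-2) \lesssim \mu n.$$
\end{proposition}

\begin{proof}
Set $N=K_X+3H$ and $M=N+D$. We will estimate $M^2$ from both sides.

On $X_0$, the corresponding classes are $N_0=K_0+3H$ and $M_0=N_0+C_0$. We have $M_0 \cdot N_0 \geq 0$, since $N_0$ is nef. A blow-up with exceptional curve $E$, at a point of multiplicity $m$, adds $E$ to the canonical class and $(1-m)E$ to the reduced total transform. So it adds $E$ to $N$ and $(2-m)E$ to $M$, which increases $M \cdot N$ by $m-2$. Moreover, $D$ is reduced and connected, so $(K_X+D) \cdot D \geq -2$. Together with $H \cdot D \geq 1$, this gives $M \cdot D>0$. Therefore
\begin{equation}
M^2=M \cdot N+M \cdot D>\sum_j (m_j-2) \geq 0.
\label{lower}
\end{equation}
By Lemma~2, we also have
\begin{equation}
0<M \cdot H=(K_0+3H+C_0) \cdot H \leq 291n.
\label{degree}
\end{equation}

A vector field tangent to a reduced curve vanishes at the singular points of that curve. Hence it lifts to the blow-up of such a point, where it is tangent to the total transform. By induction, $V$ lifts to a non-zero section of $T_X(-\log D) \otimes \cO(2\mu H)$. The bundle $\Omega^1_X(\log D)$ has rank two and determinant $\cO(K_X+D)$, so this section is a non-zero map
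$$\cO(K_X+D-2\mu H) \longrightarrow \Omega^1_X(\log D).$$
The Bogomolov--Sommese vanishing theorem \cite[Corollary~6.9]{EV} states that a line bundle with a non-zero map to $\Omega^1_X(\log D)$ has Iitaka dimension at most one. Thus the class $K_X+D-2\mu H=M-(2\mu+3)H$ is not big.

We claim that
\begin{equation}
M^2 \leq 2(2\mu+3)\, M \cdot H.
\label{upper}
\end{equation}
Otherwise, $M-sH$ has positive square for all real $s \in [0,2\mu+3]$. By the Hodge index theorem, the classes of positive square form two open cones. The class $M$ lies in the one containing $H$, by~(\ref{degree}). Hence so does $M-(2\mu+3)H$. But the classes in that cone are big, by the Riemann--Roch theorem. This proves~(\ref{upper}). The proposition follows from (\ref{lower}), (\ref{degree}) and (\ref{upper}).
\end{proof}

It remains to transfer this information from $X_0$ back to the plane. For this purpose, we order the blow-ups in a particular way. We first blow up points at which one of the branches $p_1,\ldots,p_r$ is singular, until all of these branches are smooth. Let $X_1$ be the resulting surface, with canonical class $K_1$, and let $C_1 \subset X_1$ be the strict transform of $C_0$. The sequence can then be completed to one as in Proposition~2.

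Let $\overline{m}_j \geq 2$ be the multiplicity of the strict transform of $C_0$ at the $j$-th centre of $X_1 \to X_0$. At most $r$ of these centres are points of $X_0$, and for those $\overline{m}_j=m_j \leq 2(m_j-2)+2$. Every other centre lies on an exceptional curve, so that $m_j \geq \overline{m}_j+1$, and hence $\overline{m}_j \leq 2(m_j-2)$. By Lemma~2, Proposition~2 and~(\ref{basic}),
$$K_1 \cdot C_1=K_0 \cdot C_0+\sum_j \overline{m}_j \lesssim \mu n.$$

The ramification divisor $R$ of $\pi: X_1 \to \PP^1 \times \PP^1$ is effective and does not contain $C_1$. Let $\rho_i$ be the order at $p_i$ of the Jacobian determinant of $\pi$, pulled back from $X_1$ to $\Gamma$. Let $\tau_i=\ord_{p_i} P_z$. Then
\begin{equation}
\sum_{i=1}^r \rho_i \leq R \cdot C_1=K_1 \cdot C_1+2c+2d \lesssim \mu n, \qquad \sum_{i=1}^r \tau_i \leq 3\mu n.
\label{ramification}
\end{equation}
The next lemma says that a smooth branch can only be mapped to a large cusp at the cost of a lot of ramification. It is a variant of a lemma on arcs by Denef and Loeser \cite[Lemma~3.4]{DL}.

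\begin{lemma} For every $i$, we have $b_i \leq 2\rho_i+\tau_i+a_i$.
\end{lemma}

\begin{proof}
We drop the index $i$ and suppose that $b>2\rho+\tau+a$. Choose local coordinates on $X_1$ in which the branch is the arc $\alpha(t)=(t,0)$. The functions $x,y,z$ are holomorphic in these coordinates. Let $\zeta \neq 1$ be a root of unity whose order divides the period of $b$, and set $\tilde{\alpha}(t)=(\zeta t,0)$. By~(\ref{period}), the vector
$$\epsilon=\pi(\tilde{\alpha})-\pi(\alpha)$$
has order at least $b$, and $z(\tilde{\alpha})-z(\alpha)$ has order at least $b-a$.

We first find a formal arc $\beta=\alpha+t^{b-\rho}\eta$, with $\eta \in \C[[t]]^2$, such that $\pi(\beta)=\pi(\tilde{\alpha})$. Write
$$\pi(\alpha+v)=\pi(\alpha)+Av+Q(v),$$
where $A$ is the derivative of $\pi$ along $\alpha$, and $Q$ is a power series in $t$ and $v$ of order at least two in $v$. The determinant of $A$ has order $\rho$, so the entries of $t^\rho A^{-1}$ lie in $\C[[t]]$. The equation for $\eta$ reads
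$$\eta=t^{\rho}A^{-1}\left( t^{-b}\epsilon-t^{-b}Q(t^{b-\rho}\eta) \right).$$
The first term in the bracket lies in $\C[[t]]^2$. The second is $t^{b-2\rho}$ times a power series in $t$ whose coefficients are polynomials in $\eta$. Since $b>2\rho$, the right side is a contraction in the $t$-adic metric. It therefore has a fixed point.

The series $z(\beta)$ and $z(\tilde{\alpha})$ are both roots of the polynomial $P(\pi(\tilde{\alpha}),\cdot)$. The derivative of this polynomial at $z(\tilde{\alpha})$ has order $\tau$. The difference of the two roots has order at least $\min\{b-\rho,b-a\}>\tau$. By Lemma~1, the two roots coincide. Thus $\beta$ and $\tilde{\alpha}$ have the same image in $S$, namely a non-constant arc on $C'$. The map $X_1 \to S$ is an isomorphism over the generic point of $C'$, so $\beta=\tilde{\alpha}$. This is impossible: the first coordinate of $\tilde{\alpha}$ is $\zeta t$, whereas that of $\beta$ is $t$ modulo $t^2$, because $b-\rho \geq 2$.
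\end{proof}

\begin{proof}[Proof of Theorem~2]
We claim that $B \lesssim \mu n$. This is clear if $B \leq 5\mu n$. Otherwise, it follows by summing Lemma~3 over $i$ and applying (\ref{basic}) and (\ref{ramification}). There are now two cases.

\smallskip
\noindent
i) $\mu=1$. Then $B \lesssim n$. Multiplying this with~(\ref{quadratic}) gives $eB^2 \lesssim cdn$.

\smallskip
\noindent
ii) $\mu \geq 2$. Then $e\mu^2h_1h_2<24n$, by the choice of $\mu$. Since $h_1h_2 \geq n^2/(4cd)$, we obtain
$$eB^2 \lesssim e\mu^2n^2 \leq \frac{24n^3}{h_1h_2} \leq 96\,cdn,$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem~1]
A curve as in the definition of $g$-adjacency has degree $d$ in $x$ and degree $c$ in $y$. It has a single branch at infinity, since $c$ and $d$ are coprime, so it is irreducible. Apply Theorem~2 to its branch of type $T(a,b)$, with $r=1$, $b_1=b$ and $e=a$.
\end{proof}

\section{Scissor cobordisms and crossing changes}

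The cobordisms in \cite[Proposition~1]{Ba} connect the links $T(p,kq)$ and $T(kp,q)$, which have the same area. Their algebraic nature is known, see~\cite{Fe2}. We write down the curves, in order to test Theorem~1 on them.

\begin{proposition}
Let $k,p,q \geq 2$ be pairwise coprime, with $p<q$. Then $T(a,b)=T(p,kq)$ is $g$-adjacent to $T(c,d)=T(kp,q)$, where $2g=(k-1)(q-p)$. If $q \geq 2p$, then
$$ab^2 \geq \tfrac{2}{3} \, cd \, (c+d+g).$$
\end{proposition}

\begin{proof}
The curve $(y^k-x)^p=x^q$ has the required form, since $p<q$. In the coordinates $y$ and $u=y^k-x$ at the origin, its equation is $u^p=(y^k-u)^q$. The principal part is $u^p-y^{kq}$, so the link is $T(p,kq)$. Setting $x=s^p$ and $u=s^q$, we see that the normalisation is the cyclic cover
$$y^k=s^p(1+s^{q-p})$$
of the $s$-line. It is totally ramified over $q-p+2$ points, including $0$ and $\infty$. The Riemann--Hurwitz formula gives $2g=(k-1)(q-p)$. If $q \geq 2p$, then each of $c$, $d$ and $g$ is at most $kq/2=b/2$. The inequality follows, since $ab=cd$.
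\end{proof}

Combining Proposition~3 with Theorem~1, we see that for large $k$ these cobordisms have minimal genus up to a constant factor, even if we allow the curves an arbitrary number of additional singular points.

The next statement is a negative answer to the algebraic version of Baader's question. For $k,m \geq 2$, consider the knots
$$K=T(m,k^2m+1), \qquad L=T(km,km+1).$$
For fixed $k$, their unknotting numbers are $\frac{1}{2}(km)^2$, up to an error which is linear in $m$. By \cite[Theorem~2]{Ba}, their cobordism distance is at most linear in $m$.

\begin{corollary}
If $K$ and $L$ are both $0$-adjacent to a torus knot $T(c,d)$, then
$$\sqrt{k} \, (km)^2 \lesssim cd.$$
\end{corollary}

\begin{proof}
We may assume $c \leq d$. The multiplicity of a branch is at most the degree $c$ of the function $x$, so the adjacency of $L$ implies $c \geq km$. Theorem~1, applied to $K$, gives
$$k^4m^3 \leq 2\gamma \, cd^2 \leq 2\gamma \, \frac{(cd)^2}{km}.$$
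Hence $k^5m^4 \leq 2\gamma \, (cd)^2$.
\end{proof}

For a $0$-adjacency, the number of double points (the sum of the $\delta$-invariants of the remaining singular points) is the difference of the two unknotting numbers. So if $k$ is a sufficiently large constant, passing from $K$ to $L$ via a torus knot to which both are $0$-adjacent requires a number of double points that is quadratic in $m$.

\section{Li\'enard equations}

Let $\varphi$ and $\psi$ be as in Theorem~3, and let $\Phi$ and $\Psi$ be their primitives vanishing at $0$. The function $\Psi$ has a non-degenerate critical point at the origin. Hence there is a unique analytic involution $\iota$ near $0$, other than the identity, with $\Psi \circ \iota=\Psi$. We use the following classical criterion (see \cite{CL}, \cite{BZ2}): the origin is a weak focus of order $\nu \geq 1$ if and only if $\Phi-\Phi \circ \iota$ vanishes at $0$ to order exactly $2\nu+1$.

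\begin{proof}[Proof of Theorem~3]
Let $C \subset \C^2$ be the image of the polynomial map $(\Psi,\Phi)$. It is an irreducible curve of geometric genus zero. The two coordinate functions have degrees at most $l+1$ and $k+1$ on its normalisation, so the same bounds hold for the partial degrees of its equation.

Choose a local coordinate $t$ at $0$ with $\Psi=t^2$. The involution $\iota$ becomes $t \mapsto -t$. By the criterion, the first odd exponent in the expansion of $\Phi$ is $2\nu+1$. Thus $C$ has a branch of multiplicity $2$ with characteristic exponent $2\nu+1$. Theorem~2 gives
$$2(2\nu+1)^2 \leq \gamma \, (k+1)(l+1)(k+l+2),$$
which implies the claim.
\end{proof}

\begin{remark}
At most $\nu$ limit cycles can bifurcate from a weak focus of order $\nu$. So Theorem~3 bounds the number of small limit cycles born at a weak focus by a constant multiple of $k^{3/2}$, when both degrees are at most $k$. It makes no claim about perturbations of a centre.
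\end{remark}

\end{document}
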